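# Riccati Inequalities, Volume Comparison, and Gel'fand's Inverse Problem under a Lower Ricci Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a lower bound on Ricci curvature, with no other a priori information, stabilizes Gel'fand's inverse problem at every closed Riemannian manifold. The argument has three parts. The first is a matrix Riccati inequality along almost every geodesic issuing from a smooth region of a non-collapsed RCD space. The second is a volume comparison between such a space and an arbitrary smooth model. The third shows that a smooth manifold is determined among all non-collapsed RCD spaces of its dimension by its heat kernel on an open set. Unique continuation is never used on the competing space. Boundary spectral data are also treated, for convex boundaries.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge 2$, and let $U\subset M$ be a nonempty open set. Let $X_k$ be complete connected $n$-manifolds with $\operatorname{Ric}\ge-\kappa$. Suppose there are maps $\psi_k:U\to X_k$ along which the heat kernels converge:
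$$p^{X_k}_t(\psi_ky,\psi_ky')\longrightarrow p^M_t(y,y'),\qquad y,y'\in U,\quad \tfrac12\le t\le1. \tag{1.0.1}$$
The main goal of this paper is to prove that $X_k\to M$ in the Gromov–Hausdorff topology, and that $X_k$ is diffeomorphic to $M$ for large $k$ (Theorem 4.4.1). We assume nothing about the diameter, volume or injectivity radius of $X_k$, and no upper curvature bound. The underlying uniqueness result is Theorem 4.1.

The problem of recovering a manifold from localized spectral data goes back to Gel'fand [Ge]. Uniqueness for smooth metrics follows from the boundary control method of Belishev and Kurylev [Be], [BK] and Tataru's unique continuation theorem [Ta]. The problem is ill posed, since a large piece attached through a thin neck hardly affects the data. One therefore wants the weakest geometric hypotheses that restore continuity.

Anderson, Katsuda, Kurylev, Lassas and Taylor [AKKLT] obtained continuity from two-sided Ricci bounds, together with bounds on diameter, injectivity radii and boundary geometry. Estimates under stronger hypotheses appear in [BKL] and [BILL], and collapse with bounded sectional curvature is treated in [KLLY]. The closest work is that of Honda and Lu [HL]. They prove uniqueness within the class of RCD spaces whose regular set is a Lipschitz Riemannian manifold. They deduce stability for closed manifolds with two-sided Ricci bounds, bounded diameter and volume bounded below. Their Problem A asks whether a lower Ricci bound and a diameter bound suffice. We answer this affirmatively for each fixed $M$, without the diameter bound.

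In all these works the limit spaces are regular enough for Tataru's theorem, which is applied to both spaces being compared. Under a lower Ricci bound no such theorem is available. Unique continuation can fail for Hölder coefficients [Pl], and its strong form fails on RCD spaces [DZ].

We apply Tataru's theorem to $M$ only. This yields two inequalities for a competitor $X$ with the same data. Balls in $X$ have at least the volume of the corresponding balls in $M$, and distance functions of $X$ lie below those of $M$. We then show that the second inequality and the lower Ricci bound force the reverse of the first, slightly beyond the region where the spaces are known to agree. So that region can always be enlarged.

In §2 we prove the Riccati inequality, using the needle decomposition of Klartag [Kl] and Cavalletti and Mondino [CM1]. It refines, ray by ray, the kind of $L^2$ Hessian bound used by Colding and Naber [CN]. In §3 we prove the volume comparison. In §4 we treat the inverse problem, for interior and for boundary data. The use of the constant function to measure volumes there comes from the boundary control method; see [AKKLT, §4.2] and [Ok]. Section 5 contains an auxiliary inequality for ordinary differential equations. Its proof absorbs a quadratic error into a linear term, as in the local rigidity arguments of [SU], but a sign condition replaces the linear stability estimate needed there.

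We do not prove uniqueness for two arbitrary RCD spaces, and we do not treat weighted competitors. Our modulus of continuity is not explicit. It is uniform as $M$ ranges over certain classes (Corollary 4.4.3), but we do not show that it is uniform over all $M$ with a lower Ricci bound.

**Remark.** By an *RCD space* we mean an $\mathrm{RCD}(-\kappa,n)$ space, $\kappa\ge0$, whose measure $\operatorname{Vol}$ is $n$-dimensional Hausdorff measure [DG]. Complete $n$-manifolds with $\operatorname{Ric}\ge-\kappa$ are examples. So are compact ones with convex boundary, equipped with the Neumann Laplacian [Ha]. We use the following facts.

**(F1)** RCD spaces are proper and geodesic, and their geodesics do not branch [D].

**(F2)** Let $u$ be 1-Lipschitz. Its *rays* are the maximal nontrivial geodesic segments on which $u$ increases at unit speed. On the union of the rays, $\operatorname{Vol}$ disintegrates into measures $h(t)\,dt$ on the rays. On the interior of almost every ray, $h$ is a *CD density*. This means that $h>0$, $\log h$ is locally semiconcave, and
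$$(\log h)''+\tfrac1{n-1}\big((\log h)'\big)^2\le\kappa \tag{1.0.2}$$
in the sense of measures [CM1], [CM2, §3].

**(F3)** The heat kernel is continuous. For $0<\varepsilon<1$ there is $C=C(\kappa,n,\varepsilon)$ such that
$$C^{-1}e^{-\frac{d(x,y)^2}{(4-\varepsilon)t}-Ct}\le \operatorname{Vol}(B_{\sqrt t}(x))\,p_t(x,y)\le Ce^{-\frac{d(x,y)^2}{(4+\varepsilon)t}+Ct}$$
[JLZ]. In particular $4t\log p_t(x,y)\to-d(x,y)^2$ as $t\to0$. The operator $\cos(t\sqrt{-\Delta})$ propagates supports at speed at most one [St], [CS].

**(F4)** A sequence of pointed RCD spaces with fixed $\kappa,n$, whose unit balls about the base points have volume bounded below, subconverges to an RCD space [DG]. The volume measures and the heat kernels converge [DG], [AHT]. Tangent cones are metric cones [DG]. Blowing up, and using the Gaussian form of the heat kernel at the vertex of a cone, gives
$$\lim_{t\to0}(4\pi t)^{n/2}p_t(x,x)=\Theta(x)^{-1},\qquad \Theta(x)=\lim_{r\to0}\frac{\operatorname{Vol}B_r(x)}{\omega_nr^n}.$$

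A *model space* is a compact RCD space $M$ with an open subset $M^\circ$ of full measure, such that $M^\circ$ is a smooth Riemannian $n$-manifold whose length metric is the restriction of $d$. Closed connected manifolds are model spaces, as are compact connected manifolds with convex boundary. So are non-collapsed limits of Einstein manifolds with bounded diameter and Einstein constant [CC], [CN].

## 2. The Riccati inequality

Let $X$ be an RCD space of finite volume. Let $\Omega\subset X$ be an open set on which the distance is locally that of a smooth Riemannian metric. We write $r_x=d(x,\cdot)$.

For a unit vector $v$ at $q\in\Omega$, let $\gamma_v$ be the longest minimizing geodesic of $X$ with initial velocity $v$, and let $c(v)$ be its length. By (F1) it is well defined, and for $t<c(v)$ it is the only minimizing geodesic from $q$ to $\gamma_v(t)$.

Let $\Sigma\subset\Omega$ be a smooth hypersurface, identified with an open subset of $\mathbb R^{n-1}$. We parametrize the unit vectors based on $\Sigma$ and pointing to one fixed side by $v=(q,\theta)$, where $\theta_i=\langle v,\partial_i\rangle$. The rays of $r_q$ are the geodesics from $q$. Near $q$ the volume is given by ordinary polar coordinates, and the densities in (F2) are positive. Hence, for each $q$, we can normalize them so that
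$$d\operatorname{Vol}=J_v(t)\,dt\,d\theta\qquad\text{at }x=\gamma_v(t),\quad 0<t<c(v). \tag{2.0.1}$$
We take $J$ jointly measurable. It is a CD density in $t$ for almost every $v$.

Each $r_x$ is locally semiconcave on $\Omega\setminus\{x\}$, being locally an infimum of uniformly smooth functions. By Alexandrov's theorem, at almost every $q\in\Sigma$ the function $r_x|_\Sigma$ has a second order Taylor expansion, and its gradient is differentiable relative to the set where it exists. Call such a pair $(x,q)$ *regular*. By (2.0.1) and Fubini's theorem, for almost every $v$ the matrix
$$G_v(t)=-\big(\partial_i\partial_j\,r_{\gamma_v(t)}\big)(q) \tag{2.0.2}$$
is defined for almost every $t\in(0,c(v))$. The triangle inequality gives
$$r_{\gamma_v(t)}-r_{\gamma_v(s)}\le t-s\quad(s<t),\qquad\text{with equality at }q. \tag{2.0.3}$$
Thus $G_v$ is nondecreasing. Taking $s$ small, we also see that $\nabla(r_{\gamma_v(t)}|_\Sigma)(q)=-\theta$ at regular pairs.

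For small $t$ everything is smooth. Regard $\theta_i=-\partial_ir_x(q)$ as functions of $x$. Differentiating $|\nabla_xd(x,q)|^2=1$ twice in $q$ gives $G'_{ij}=\langle\nabla\theta_i,\nabla\theta_j\rangle$. So $G'$ is the inverse of the metric on the distance sphere, and
$$G'>0,\qquad J=(\det G')^{-1/2}. \tag{2.0.4}$$
We show that this structure persists after the geodesic leaves $\Omega$. Matrix norms are Hilbert–Schmidt norms.

**Theorem 2.1.** *For almost every $v$, $G_v$ agrees almost everywhere with a $C^1$ function on $(0,c(v))$. Its derivative $A$ is positive definite and locally absolutely continuous, and $J_v=(\det A)^{-1/2}$. With $\ell=\log J_v$ and $S=-\frac12A^{-1/2}A'A^{-1/2}$, we have*
$$\ell''+|S|^2\le\kappa \tag{2.0.5}$$
*in the sense of measures.*

In §2.1 we apply (F2) to many different wave fronts containing a given geodesic. In §2.2 we combine the resulting scalar inequalities.

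### §2.1: Families of wave fronts

**Lemma 2.1.1.** *For almost every $v$, the following holds for each symmetric rational matrix $B$ and each $s$ at which $G_v$ is defined. If $G_v(s)>B$, then $J_v|\det(G_v-B)|$ agrees almost everywhere on $(s,c(v))$ with a CD density. If $G_v(s)<B$, the same is true on $(0,s)$.*

*Proof.* Fix $B$ and a closed ball $Q\subset\Sigma$ with rational center and radius. For $k\in\mathbb R^{n-1}$ put
$$a_k(q)=\tfrac12Bq\cdot q+k\cdot q,\qquad u_k(x)=\max_Q\,(r_x+a_k).$$
The function $u_k$ is 1-Lipschitz. For $v=(q,\theta)$ with $q$ interior to $Q$, set $k=\theta-Bq$. Let $I_v$ be the set of $t\in(0,c(v))$ for which $q$ is the only maximum point of $r_{\gamma_v(t)}+a_k$ on $Q$. By (2.0.3), $I_v$ is empty or an interval ending at $c(v)$. On it $u_k(\gamma_v(t))=t+a_k(q)$, so $\gamma_v(I_v)$ lies in a ray of $u_k$.

For fixed $k$, different points $q$ give different rays. Indeed, suppose $u_k(x')=u_k(x)+d(x,x')$ and $q'$ is a maximum point for $x'$. Then
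$$r_x(q')+a_k(q')\ge u_k(x')-d(x,x')=u_k(x),$$
so $q'$ is also a maximum point for $x$.

Let $E_k$ be the set of points $x=\gamma_v(t)$ with $v=(q,k+Bq)$, $t\in I_v$ and $(x,q)$ regular. For fixed $x$, consider the set of those $q$ that arise in this way for some $k$. On this set the map
$$q\mapsto k=-\nabla r_x(q)-Bq$$
is injective, by uniqueness of the maximum point. It is differentiable relative to the set, with derivative $G-B$. The area formula therefore gives $dk=|\det(G-B)|\,dq$.

Now integrate in $x$, use (2.0.1), and note that $dq\,d\theta=dq\,dk$. For Borel $\Phi\ge0$ we get
$$\int dk\int_{E_k}\Phi(x,k)\,d\operatorname{Vol}=\int dk\int dq\int_{I_v}\Phi(\gamma_v(t),k)\,J_v\,|\det(G_v-B)|\,dt .$$
For almost every $k$, this is a disintegration of $\operatorname{Vol}|_{E_k}$ along rays of $u_k$. Compare it with the one given by (F2). By uniqueness of disintegration, for almost every $v$ the function $J_v|\det(G_v-B)|$ agrees almost everywhere on $I_v$ with a constant multiple of a CD density. Discard the exceptional sets for the countably many pairs $(B,Q)$.

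If $G_v(s)>B$, then $q$ is a strict local maximum point of $r_{\gamma_v(s)}+a_k$. Hence $s\in I_v$ for some $Q$. The determinant does not vanish for $t>s$, so the constant multiple is positive. This proves the first assertion.

For the second, replace the maximum by the minimum. Then (2.0.3) shows that $I_v$ is empty or an interval beginning at $0$. Minimum points persist forward along rays of $u_k$, and the rest of the argument is unchanged. ∎

### §2.2: Proof of Theorem 2.1

Fix $v$ as in Lemma 2.1.1, with $J=J_v$ a CD density. On a compact subinterval of $(0,c(v))$ the monotone function $G$ is bounded. For $B$ sufficiently negative, $\log\det(G-B)$ agrees there almost everywhere with a difference of semiconcave functions. By monotonicity,
$$\log\det(G(t')-B)-\log\det(G(t)-B)\ge C^{-1}|G(t')-G(t)|,\qquad t<t'.$$
So $G$ has a locally Lipschitz representative. Put $A=G'\ge0$ and $W=(G-B)^{-1}$.

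Near any point at which $G-B$ is definite, $\operatorname{tr}(WA)=(\log|\det(G-B)|)'$ has bounded variation. Near a given point we can choose finitely many such $B$ whose matrices $W$ form a basis of the symmetric matrices. Hence $A$ is locally of bounded variation. Inequality (1.0.2) now reads
$$\ell''+\operatorname{tr}(WA')-\operatorname{tr}(WAWA)+\tfrac1{n-1}\big(\ell'+\operatorname{tr}(WA)\big)^2\le\kappa. \tag{2.2.1}$$
At each point, the matrices $W$ allowed here are dense among all positive definite and all negative definite matrices.

Let $\mu$ be the sum of the total variations of the singular parts of $\ell''$ and $A'$. Taking singular parts in (2.2.1), we find that at $\mu$-almost every point
$$\frac{d\ell''}{d\mu}+\operatorname{tr}\Big(W\frac{dA'}{d\mu}\Big)\le0\qquad\text{for every definite }W.$$
Replace $W$ by $\lambda W$ and let $\lambda\to\pm\infty$. This shows that $A'$ has no singular part, so $A$ is locally absolutely continuous.

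By (2.0.4), $A>0$ for small $t$. Consider the maximal interval starting at $0$ on which $A>0$. At almost every point of it, the absolutely continuous part of (2.2.1) holds for every definite $W$. Choose $W$ by
$$A^{1/2}WA^{1/2}=\lambda I-S,$$
which is definite when $|\lambda|$ is large. With
$$\beta=\ell'-\operatorname{tr}S=\tfrac12\big(\log(J^2\det A)\big)',$$
the inequality becomes
$$\ell''_{\rm ac}+|S|^2+2\lambda\beta+\frac{\beta^2}{n-1}\le\kappa .$$
Letting $\lambda\to\pm\infty$ gives $\beta=0$. Then (2.0.5) follows, since the singular part of $\ell''$ is nonpositive. Also $J^2\det A=1$, by (2.0.4). Since $J$ is locally bounded, $\det A$ cannot tend to zero inside $(0,c(v))$. So the interval is all of $(0,c(v))$. ∎

## 3. Volume comparison with a smooth model

Keep $X$ and $\Omega$ as in §2, and let $M$ be a model space. Assume that $\Omega$ is also an open subset of $M^\circ$, and that the two distances agree on $\Omega\times\Omega$. We make the following hypothesis:
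$$\text{for all }x\in X,\ q\in\Omega\text{ there is }y\in M\text{ with }\ r_x\le r_y\text{ on }\Omega,\quad r_x(q)=r_y(q). \tag{3.0.1}$$
Let $B^M_\rho(p)\subset\Omega$, with $\rho$ so small that $B^M_{10\rho}(p)$ is a strongly convex ball in $M^\circ$. Let $y_0\in\partial B^M_\rho(p)$, and let $q_0$ be the midpoint of the segment $[p,y_0]$.

**Theorem 3.1.** *Under hypothesis (3.0.1), there is $R>d(q_0,y_0)$ such that, for all $q$ near $q_0$,*
$$\int_0^R\operatorname{Vol}B^X_r(q)\,dr\le\int_0^R\operatorname{Vol}B^M_r(q)\,dr. \tag{3.0.2}$$

The ball $B^M_R(q_0)$ contains $y_0$, which need not lie in $\Omega$. Unlike the Bishop–Gromov inequality, the theorem assumes no relation between $\kappa$ and the curvature of $M$.

### §3.1: Comparison of Hessians

Let $\sigma_v$ be the geodesic of $M$ with initial velocity $v$. Denote by $J_0$, $G_0$ and $A_0=G_0'$ the objects of §2 formed in $M$. For $q$ near $q_0$ and $0<t\le\rho$ they are smooth and satisfy (2.0.4).

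**Lemma 3.1.1.** *For almost every $v$ based on a hypersurface $\Sigma$ near $q_0$, we have $G_v(t)\ge G_0(t)$ for $0<t<\min(c(v),\rho)$.*

*Proof.* Let $x=\gamma_v(t)$, and take $y$ from (3.0.1), so that $d(q,y)=t$. Let $q'\in\Omega$ lie on the segment $[q,y]$ of $M$, at a small distance $s$ from $q$. Then $r_x(q')\le r_y(q')=t-s$. So $[q,q']$ is the beginning of a minimizing geodesic of $X$ from $q$ to $x$. That geodesic must be $\gamma_v$, and hence $y=\sigma_v(t)$.

Thus $r_{\sigma_v(t)}-r_{\gamma_v(t)}$ has a minimum at $q$. Its Hessian along $\Sigma$ is $G_v(t)-G_0(t)$, for almost every $t$. The result follows by continuity. ∎

### §3.2: Proof of Theorem 3.1

Put $a=\rho/2$, and let $v_0$ be the direction of $[q_0,y_0]$. Then
$$\overline{B^M_a(q_0)}\setminus\{y_0\}\subset B^M_\rho(p)\subset\Omega. \tag{3.2.1}$$
Foliate a neighborhood of $q_0$ by coordinate hyperplanes $\Sigma$ transversal to $v_0$. Let $\mathcal W$ be a compact neighborhood of $v_0$ in the unit tangent bundle, consisting of vectors transversal to the leaves. Take $R=a+h$ and $d(q,q_0)<h/2$, with $h>0$ small.

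The two sides of (3.0.2) are the integrals of $(R-r_q)_+$ over $X$ and over $M$. We compare them in polar coordinates about $q$, setting $J_v(t)=0$ for $t\ge c(v)$.

If $v\notin\mathcal W$ and $h$ is small, then $\sigma_v([0,R])\subset\Omega$, by (3.2.1) and compactness. These geodesics minimize in both spaces and contribute equally to the two sides.

If $v\in\mathcal W$, then $\sigma_v(t)\in\Omega$ for $t<a-h/2$. On that interval $\gamma_v=\sigma_v$, $J_v=J_0$ and $G_v=G_0$. Map $[a-h,a+h]$ affinely onto $[0,1]$. Replace $A$ and $A_0$ by $LAL$ and $LA_0L$, where $L=A_0(a-h)^{-1/2}$. This multiplies $(\det A)^{-1/2}$ and $(\det A_0)^{-1/2}$ by the same constant, and the congruence does not change $|S|$.

In the new variable, $A_0(0)=I$ and $|A_0'|+|A_0''|\le Ch$, uniformly for $v\in\mathcal W$. The right side of (2.0.5) becomes $4h^2\kappa$. Lemma 3.1.1 says that $\int_0^t(A-A_0)\ge0$. So for small $h$, Theorem 2.1 and Proposition 5.1 below give
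$$\int_0^R(R-t)J_v(t)\,dt\le\int_0^R(R-t)J_0(t)\,dt$$
for almost every $v\in\mathcal W$.

Integrating over directions proves (3.0.2) for almost every $q$ on each leaf. Both sides are continuous in $q$, so it holds for all $q$ near $q_0$. ∎

## 4. Gel'fand's inverse problem

Let $M$ be a model space. An *observation set* is a nonempty open subset of $M^\circ$ or, when $M$ is a smooth manifold with convex boundary, of $\partial M$. We fix an observation set $U$. If $U\subset\partial M$, we assume that the second fundamental form is positive definite at some point of $U$.

**Theorem 4.1.** *Let $X$ be any RCD space of dimension $n$, not assumed compact. Let $\psi:U\to X$ be a map such that*
$$p^X_t(\psi y,\psi y')=p^M_t(y,y'),\qquad y,y'\in U,\quad t>0. \tag{4.0.1}$$
*Then $\psi$ extends to an isometry of $M$ onto $X$.*

We use Tataru's theorem in the following form; see [Ta], [KKL, Theorem 3.16] and [HL, §4].

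**(UC)** Let $V$ be an observation set, and let $w$ be a smooth solution of the wave equation on $\mathbb R\times M^\circ$. If $V\subset\partial M$, assume that $w$ is smooth up to the boundary and satisfies the Neumann condition. If $w=0$ on $(-s,s)\times V$, then $w(0,y)=0$ for all $y\in M^\circ$ with $d(y,V)<s$.

In §4.1 we derive the two inequalities described in §1. In §4.2 we prove Theorem 4.1 for interior data, and in §4.3 for boundary data. Stability is deduced in §4.4.

### §4.1: Transplantation

By (UC), no eigenfunction of $M$ vanishes on $U$. Hence the functions $p_t^M(y,\cdot)$, with $y\in U$ and $t>0$, span a dense subspace of $L^2(M)$. Their inner products are the numbers $p^M_{t+t'}(y,y')$. So (4.0.1) defines a linear isometry
$$T:L^2(M)\to L^2(X),\qquad Tp^M_t(y,\cdot)=p^X_t(\psi y,\cdot),$$
which is not known to be onto. Both $T$ and $T^*$ intertwine the heat semigroups, and hence all bounded functions of the Laplacians.

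In particular $T1$ is a nonzero constant in $L^2(X)$, so $X$ has finite volume. Letting $t\to\infty$ in (4.0.1) gives
$$\operatorname{Vol}X=\operatorname{Vol}M,\qquad T1=1. \tag{4.1.1}$$

Let $Z$ be the set of $y\in M$ for which there is $x\in X$ with $Tp_t^M(y,\cdot)=p_t^X(x,\cdot)$ for all $t>0$. We write $x=\psi y$. Then (4.0.1) holds on $Z\times Z$. By (F3), $\psi:Z\to X$ is well defined and preserves distances. The set $Z$ contains $U$, and it is closed, since $X$ is complete and $x\mapsto p_t(x,\cdot)$ is continuous into $L^2$. For $x\in X$ and $q\in Z$ we write $r_x(q)=d(x,\psi q)$.

In the next three lemmas, $V$ is any observation set contained in $Z$.

**Lemma 4.1.1.** *If $q\in V$ and $r>0$, then $T$ maps $L^2(B_r(q))$ into $L^2(B_r(\psi q))$. Moreover*
$$\operatorname{Vol}B_r(\psi q)\ge\operatorname{Vol}B_r(q). \tag{4.1.2}$$

*Proof.* Suppose $f\in L^2(X)$ vanishes on $B_r(\psi q)$. Take $\chi\in C_0^\infty(-\varepsilon,\varepsilon)$ and put
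$$u(t)=\int\chi(s)\cos\big((t-s)\sqrt{-\Delta}\big)f\,ds .$$
By finite propagation speed, $u(t)=0$ on $B_\varepsilon(\psi q)$ for $|t|<r-2\varepsilon$.

The function $w=T^*u$ solves the wave equation on $M$ and lies in the domain of every power of $\Delta$. So it has the regularity required in (UC). For $y\in V\cap B_\varepsilon(q)$ and $|t|<r-2\varepsilon$, (F3) gives
$$w(t,y)=\lim_{s\to0}\langle w(t),p_s^M(y,\cdot)\rangle=\lim_{s\to0}\langle u(t),p_s^X(\psi y,\cdot)\rangle=0 .$$
By (UC), $w(0)=0$ on $B_{r-2\varepsilon}(q)$. Letting $\varepsilon\to0$, with $\chi$ an approximate identity, we find that $T^*f=0$ on $B_r(q)$. This is the first assertion.

Next, suppose $D\subset M$ and $D'\subset X$ are sets such that $T1_D$ vanishes outside $D'$. By (4.1.1) and the Cauchy–Schwarz inequality,
$$\operatorname{Vol}D=\langle T1_D,1_{D'}\rangle\le(\operatorname{Vol}D)^{1/2}(\operatorname{Vol}D')^{1/2}. \tag{4.1.3}$$
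This gives (4.1.2). For later use, note that if $\operatorname{Vol}D=\operatorname{Vol}D'$, then equality in (4.1.3) forces $T1_D=1_{D'}$. ∎

**Lemma 4.1.2.** *For $x\in X$ and $q\in V$, there is $y\in M$ with $r_x\le r_y$ on $V$ and $r_x(q)=r_y(q)$.*

*Proof.* Let $f$ be the indicator function of $B_\varepsilon(x)$. By Lemma 4.1.1, every $y\in\operatorname{supp}T^*f$ satisfies $r_y\ge r_x-\varepsilon$ on $V$. On the other hand,
$$\langle T^*f,p_t^M(q,\cdot)\rangle=\int_{B_\varepsilon(x)}p^X_t(\psi q,\cdot)\,d\operatorname{Vol}.$$
Apply the lower bound in (F3) on the right and the upper bound on the left, and let $t\to0$. It follows that $\operatorname{supp}T^*f$ contains a point with $r_y(q)\le r_x(q)+\varepsilon$. Now let $\varepsilon\to0$ and use the compactness of $M$. ∎

**Lemma 4.1.3.** *Let $V'\subset V$, and suppose that equality holds in (4.1.2) for all $q\in V'$ and $r\le R$. Let $y\in M$ satisfy $\sup_{V'}r_y<R$. Assume that each of $M$ and $X$ contains at most one point whose distance function equals $r_y$ on $V'$. Then $y\in Z$.*

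*Proof.* Let $D$ be a finite intersection of balls with centers in $V'$ and radii at most $R$. Let $D'$ be the corresponding intersection in $X$. We claim that $T1_D=1_{D'}$.

For one ball this is the equality case of (4.1.3). If it holds for $D_1$ and $D_2$, then
$$\operatorname{Vol}(D_1'\cap D_2')=\langle T1_{D_1},T1_{D_2}\rangle=\operatorname{Vol}(D_1\cap D_2).$$
By Lemma 4.1.1, $T1_{D_1\cap D_2}$ vanishes outside $D_1'\cap D_2'$. So the equality case applies again, and the claim follows by induction.

Let $\{q_i\}$ be dense in $V'$. Define $E_j\subset M$ and $E_j'\subset X$ as the sets of points $z$ with
$$r_y(q_i)-1/j\le r_z(q_i)<r_y(q_i)+1/j,\qquad i\le j.$$
For large $j$, inclusion–exclusion gives $T1_{E_j}=1_{E_j'}$. The set $E_j$ is a neighborhood of $y$, so both sets have the same positive volume. By compactness and the uniqueness assumption, $E_j$ shrinks to $y$ and $E_j'$ shrinks to a point $x$. Apply the heat semigroup to $T1_{E_j}=1_{E_j'}$, divide by the volume, and let $j\to\infty$. We obtain $Tp_t^M(y,\cdot)=p_t^X(x,\cdot)$. ∎

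### §4.2: Determining the space

Let $\Omega$ be the interior of $Z\cap M^\circ$. In this subsection we prove Theorem 4.1 assuming $\Omega\neq\emptyset$. This holds automatically for interior data.

First we check that $\psi(\Omega)$ is open in $X$. Let $D=\overline{B_r(y)}\subset\Omega$. The map $\psi$ preserves Hausdorff measure and the heat kernel, so
$$\int_{X\setminus\psi(D)}p_t^X(\psi y,\cdot)=\int_{M\setminus D}p_t^M(y,\cdot)\le e^{-r^2/5t}$$
for small $t$. If the open set $B_{r/2}(\psi y)\setminus\psi(D)$ were nonempty, this would contradict the lower bound in (F3). So $\psi(\Omega)$ is open.

We now identify $\Omega$ with $\psi(\Omega)$. This puts us in the setting of §3, and Lemma 4.1.2 supplies hypothesis (3.0.1).

Suppose $\Omega\ne M^\circ$. Since $M^\circ$ is connected, $\Omega$ has a boundary point in $M^\circ$. Take $p\in\Omega$ close to it, and let $y_0$ be a point of $M\setminus\Omega$ nearest to $p$. Theorem 3.1 applies with $\rho=d(p,y_0)$. Comparing (3.0.2) with (4.1.2), we conclude that
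$$\operatorname{Vol}B_r^X(q)=\operatorname{Vol}B_r^M(q)$$
for all $q$ in a small ball $V'$ about $q_0$ and almost every $r\le R$. By left continuity this holds for every $r\le R$.

After shrinking $V'$, all $y$ near $y_0$ satisfy $\sup_{V'}r_y<R$. Suppose a point $z$ of $M$ or of $X$ has $r_z=r_y$ on $V'$. Then $r_z$ decreases at unit speed along an initial piece of $[q_0,y]$. So $z$ is the endpoint of a minimizing geodesic of length $d(q_0,y)$ that begins with this piece. By (F1) there is at most one such $z$ in each space.

Lemma 4.1.3 now shows that $Z$ contains a neighborhood of $y_0$. This contradicts $y_0\notin\Omega$.

Thus $\Omega=M^\circ$, and $Z=M$ because $Z$ is closed. The image $\psi(M)$ is compact, and it has full measure by (4.1.1). Hence $\psi(M)=X$. ∎

### §4.3: Boundary data

Now let $U\subset\partial M$, with $\partial M$ strictly convex at $z_0\in U$. By §4.2, it suffices to show that $Z$ has an interior point. Write $B_s$ and $B'_s$ for the balls about $z_0$ and $\psi z_0$.

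We work in a neighborhood of $z_0$ in which geodesics are unique and minimizing, and small balls are convex. There a point $y$ is determined by the restriction of $r_y$ to any open piece of the nearby boundary, since this restriction gives the direction and the distance to $y$. Strict convexity has two elementary consequences.

**(a)** There are $s_1>0$ and a nonempty open set $\Gamma_1\subset U$ with the following property. For $z\in\Gamma_1$ and $y\in B_{s_1}$, the segment $[z,y]$ extends to a minimizing geodesic whose other end is in $U$. This holds because short chords ending at $z_0$ are transversal to $\partial M$.

**(b)** Let $\Gamma$ be a neighborhood of $z_0$ in $\partial M$. If $s$ is small, every segment in $B_s$ extends, at one of its ends, to a minimizing geodesic ending in $\Gamma$. This holds because the distance to $\partial M$ is concave along geodesics near $z_0$, and uniformly concave along nearly tangential ones.

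*Step 1: a projection.* Suppose $y\in B_{s_1}$ and $r_x\le r_y$ on $U$. For a chord $[z,z']$ through $y$ as in (a),
$$d(z,z')\le r_x(z)+r_x(z')\le r_y(z)+r_y(z')=d(z,z').$$
Hence $r_x=r_y$ on $\Gamma_1$. So for each $x$ there is at most one such $y$.

Put $s_2=s_1/3$ and $\Gamma_2=U\cap B_{s_2}$. For $x\in B'_{s_2}$ and $q\in\Gamma_2$, the point $y$ given by Lemma 4.1.2 lies in $B_{s_1}$. It is therefore independent of $q$; call it $\pi x$. Then
$$r_x=r_{\pi x}\quad\text{on }\Gamma_2. \tag{4.3.1}$$
In particular $d(x,\psi z_0)=d(\pi x,z_0)$.

The map $\pi$ takes $B'_s$ onto $B_s$ for $s\le s_2$. Indeed, for $y\in B_s$, Lemma 4.1.1 shows that the nonzero function $T1_{B_\varepsilon(y)}$ is supported where $r_x\le r_y+\varepsilon$ on $U$. Letting $\varepsilon\to0$, we get a point $x$ with $r_x\le r_y$, and then $\pi x=y$.

By (b) and (4.3.1), $\pi$ is 1-Lipschitz on some ball $B'_{s_3}$. We take $s_3$ so small that $\partial M\cap B_{s_3}\subset\Gamma_2$, and put $s_4=s_3/3$ and $\Gamma_4=\partial M\cap B_{s_4}$. For $x\in B'_{s_4}$ and $z\in\Gamma_4$, the map $\pi$ then takes any minimizing geodesic from $x$ to $\psi z$ isometrically onto $[\pi x,z]$.

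*Step 2: injectivity.* Suppose distinct points $x,x'\in B'_{s_4}$ have the same image $y$. By (4.3.1), $y\notin\partial M$. For $z\in\Gamma_4$, minimizing geodesics from $x$ and $x'$ to $\psi z$ cannot meet before $\psi z$, by (F1). So every point of $[y,z)$ has at least two preimages.

As $z$ varies, these points fill a set with nonempty interior. Apply the same argument to them, with $z=z_0$. The points with at least two preimages then contain a cone of positive solid angle at $z_0$.

Since $\pi$ is 1-Lipschitz, [F, 2.10.11] gives
$$\operatorname{Vol}B'_s\ge\int_{B_s}\#\pi^{-1}(y)\,d\operatorname{Vol}(y).$$
Hence $\Theta(\psi z_0)>\Theta(z_0)$. But these densities are equal, by (4.0.1) and (F4). So $\pi$ is injective on $B'_{s_4}$.

*Step 3: conclusion.* Let $x,x'\in B'_s$, with $s$ small. By (b), the segment $[\pi x,\pi x']$ extends to a point $z\in\Gamma_4$, say beyond $\pi x'$. A minimizing geodesic from $x$ to $\psi z$ contains a preimage of $\pi x'$, which must be $x'$. Hence $d(x,x')=d(\pi x,\pi x')$, and $\pi:B'_s\to B_s$ is an isometry.

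Lemma 4.1.3 now applies, with $V'=\partial M\cap B_{s/8}$ and $R=s/2$, to every $y\in B_{s/8}$. So $Z$ has an interior point. This completes the proof of Theorem 4.1. ∎

### §4.4: Stabilization

We keep $M$ and $U$ as in Theorem 4.1, and fix $\kappa\ge0$.

**Theorem 4.4.1.** *Let $X_k$ be non-collapsed $\mathrm{RCD}(-\kappa,n)$ spaces. Suppose that (1.0.1) holds for $y,y'$ in a dense subset of $U$. Then $X_k$ is compact for large $k$, and $X_k\to M$ in the measured Gromov–Hausdorff topology. If $M$ and the $X_k$ are smooth manifolds without boundary, then $X_k$ is diffeomorphic to $M$ for large $k$.*

*Proof.* We may take the dense subset $U_0$ to be countable. Fix $y_1\in U_0$ and put $x_k=\psi_ky_1$. The numbers $p_1^{X_k}(x_k,x_k)$ are bounded, so (F3) bounds $\operatorname{Vol}B_1(x_k)$ from below. For $y\in U_0$, the numbers $p_1^{X_k}(x_k,\psi_ky)$ have a positive limit, so (F3) bounds $d(x_k,\psi_ky)$ from above.

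By (F4), any subsequence has a further subsequence along which $(X_k,x_k)$ converges to an RCD space $X$, and $\psi_ky\to\psi y$ for each $y\in U_0$. The heat kernels converge. So (4.0.1) holds on $U_0$ for $\frac12\le t\le1$, and then for all $t>0$ by analyticity. By (F3), $\psi$ preserves distances. It therefore extends to $U$, and (4.0.1) persists.

By Theorem 4.1, $X$ is isometric to $M$. Geodesic spaces with a compact pointed limit have eventually bounded diameter, so the convergence is global. The last assertion follows from [CC, Theorem A.1.12]. ∎

Next we pass to the spectral data used in [AKKLT].

**Corollary 4.4.2.** *Let $X_k$ be compact connected $n$-manifolds with $\operatorname{Ric}\ge-\kappa$, diameter at most $D$, and empty or convex boundary. Let $\psi_k:U\to X_k$ be measurable maps. Suppose that, for some real orthonormal bases of Neumann eigenfunctions of $X_k$ and $M$ and for each $j$,*
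$$\lambda_j^k\to\lambda_j,\qquad\phi_j^k\circ\psi_k\to\phi_j\ \text{ in }L^2(U).$$
*Then $X_k\to M$ in the Gromov–Hausdorff topology.*

*Proof.* Along a subsequence of any given subsequence, the eigenfunctions converge pointwise on a dense subset of $U$. The first eigenfunction is $\pm(\operatorname{Vol}X_k)^{-1/2}$, so the volumes are bounded below. By the Bishop–Gromov inequality and (F3), $p_{1/4}^{X_k}\le C$. Hence, for $t\ge\frac12$,
$$\sum_{j\ge N}e^{-\lambda_j^kt}\,|\phi_j^k(x)\phi_j^k(x')|\le Ce^{-\lambda_N^k/4}.$$
So the eigenfunction expansions of the heat kernels converge, and Theorem 4.4.1 applies. ∎

The true manifold may also be allowed to vary.

**Corollary 4.4.3.** *Let $\mathcal K$ be a class of closed $n$-manifolds with $\operatorname{Ric}\ge-\kappa$, diameter bounded above and volume bounded below. Assume that all its Gromov–Hausdorff limits are model spaces. Given $\varepsilon,r>0$, there is $\delta>0$ with the following property. Let $M\in\mathcal K$, let $B\subset M$ be a ball of radius $r$, and let $X$ be any complete connected $n$-manifold with $\operatorname{Ric}\ge-\kappa$. If a map $\psi:B\to X$ satisfies*
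$$|p_t^X(\psi y,\psi y')-p_t^M(y,y')|\le\delta,\qquad y,y'\in B,\quad\tfrac12\le t\le1,$$
*then $d_{GH}(M,X)<\varepsilon$.*

*Proof.* Otherwise take counterexamples with $\delta_k\to0$. Pass to a subsequence along which $M_k$ converges to a model space $M$, and $B_k$ to a ball $B$. For each $y$ in a countable dense subset of $B\cap M^\circ$, choose $y_k\in B_k$ with $y_k\to y$. By (F4), the maps $y\mapsto\psi_ky_k$ satisfy (1.0.1). Hence $X_k\to M$ as well, a contradiction. ∎

This applies to Einstein manifolds with bounded Einstein constant and diameter and with volume bounded below. It also applies to manifolds with uniform bounds on diameter, injectivity radius, and the curvature and all its derivatives.

## 5. An auxiliary inequality

Here we prove the one-dimensional result used in §3.2. All matrices are symmetric, of size $n-1$.

**Proposition 5.1.** *There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $A_0$ be a $C^2$ matrix function on $[0,1]$ with $A_0(0)=I$ and $|A_0'|+|A_0''|\le\varepsilon$. Let $0<b\le1$. Let $A$ be positive definite and locally absolutely continuous on $[0,b)$, and equal to $A_0$ near $0$. Put*
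$$J=(\det A)^{-1/2},\qquad J_0=(\det A_0)^{-1/2},\qquad S=-\tfrac12A^{-1/2}A'A^{-1/2}.$$
*Assume that, on $[0,b)$,*
$$(\log J)''+|S|^2\le\varepsilon,\qquad F(t):=\int_0^t(A-A_0)\,ds\ge0,$$
*the first inequality being in the sense of distributions. Then*
$$\int_0^b(1-t)J\,dt\le\int_0^1(1-t)J_0\,dt. \tag{5.0.1}$$

*Proof.* We use a small constant $\eta=\eta(n)$, and then take $\varepsilon$ much smaller than $\eta$. Constants $C$ depend only on $n$. Set $J=0$ on $[b,1]$, and on $[0,b)$ write
$$\tau=1-t,\qquad E=A-A_0,\qquad\delta=\log(J/J_0),\qquad f=J_0\operatorname{tr}(A_0^{-1}F).$$
Since $F\ge0$, we have $|F|\le2f$. This is the only use of the sign of $F$.

The function $\delta$ vanishes near $0$ and satisfies
$$\delta''+|S|^2\le C\varepsilon. \tag{5.0.2}$$
Take $\delta'$ right continuous. Then
$$\delta\le C\varepsilon,\qquad\delta'\le C\varepsilon,\qquad\int_0^t|S|^2\le C\varepsilon-\delta'(t). \tag{5.0.3}$$
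Let $t_1\in(0,b]$ be the supremum of the $t<b$ such that, on $[0,t]$,
$$f\le\eta\tau,\qquad-\delta'\le\eta/\tau. \tag{5.0.4}$$
On $[0,t_1)$ we then have $\tau|\delta'|\le\eta$ and $\int_0^t|S|^2\le2\eta/\tau$.

*Step 1: $|E|\le C\sqrt\eta$ on $[0,t_1)$.* Fix $t<t_1$, and consider the interval $[t-\tau,t]\cap[0,1]$. The integral of $|S|$ over it is at most $\sqrt{2\eta}$. Since $-2|S|A\le A'\le2|S|A$, we get
$$e^{-3\sqrt\eta}A(t)\le A(s)\le e^{3\sqrt\eta}A(t)$$
for $s$ in this interval. If the interval contains $0$, the claim follows from $A(0)=I$. Otherwise the mean of $E$ over it is $(F(t)-F(t-\tau))/\tau$, which is $O(\eta)$ by (5.0.4). So the mean of $A$ is $I+O(\eta)$, and the claim follows again.

Consequently, on $[0,t_1)$ we have $|E'|\le C(|S|+\varepsilon)$. Expanding the determinant gives the two formulas
$$f'=-2(J-J_0)+O(|E|^2+\varepsilon f),\qquad f'=-2J_0\delta+O(|E|^2+\varepsilon f). \tag{5.0.5}$$

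*Step 2: control of the quadratic terms.* For $u<t_1$ put
$$\mathcal L=(1-u)f(u)+\int_0^uf,\qquad\mathcal E=\int_0^u\tau|E|^2,\qquad\mathcal S=\int_0^u\tau^2f|S|^2 .$$
Multiply (5.0.2) by $\tau^2f\ge0$ and integrate by parts:
$$\mathcal S\le C\varepsilon\mathcal L-(\tau^2f\delta')(u)-2\int_0^u\tau f\delta'+\int_0^u\tau^2f'\delta' .$$
Since $\tau|\delta'|\le\eta$, the first three terms are at most $C\eta\mathcal L$. By the second formula in (5.0.5), the last term is at most
$$-\int_0^u\tau^2J_0\,(\delta^2)'+C\eta(\mathcal E+\mathcal L).$$
The function $\tau^2J_0$ is decreasing and $\delta(0)=0$, so the first term here is nonpositive. Therefore
$$\mathcal S\le C\eta(\mathcal L+\mathcal E). \tag{5.0.6}$$

Next, since $E=F'$,
$$\mathcal E=(1-u)\langle F,E\rangle(u)+\int_0^u\langle F,E\rangle-\int_0^u\tau\langle F,E'\rangle .$$
By Step 1, the Cauchy–Schwarz inequality and (5.0.6),
$$\mathcal E\le C\sqrt\eta\,\mathcal L+C\sqrt{\mathcal L\mathcal S}\le C\sqrt\eta\,(\mathcal L+\mathcal E).$$
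For small $\eta$ this gives $\mathcal E\le C\sqrt\eta\,\mathcal L$.

Now $\int_0^u\tau f'=\mathcal L$. So the first formula in (5.0.5) yields
$$\int_0^u\tau(J-J_0)=-\tfrac12\mathcal L+O(\sqrt\eta\,\mathcal L)\le-\tfrac14(1-u)f(u). \tag{5.0.7}$$

*Step 3: the remaining interval.* If $t_1=b$, then (5.0.1) follows from (5.0.7), because $J=0$ on $[b,1]$. Otherwise put $\tau_1=1-t_1$. By continuity of $f$ and right continuity of $\delta'$, either $f(t_1)=\eta\tau_1$ or $\delta'(t_1)\le-\eta/\tau_1$.

In the first case, (5.0.7) bounds the integral of $\tau(J-J_0)$ over $[0,t_1]$ by $-\eta\tau_1^2/4$. By (5.0.3), the integral over $[t_1,1]$ is at most $C\varepsilon\tau_1^2$. The sum is negative.

In the second case, (5.0.2) and (5.0.3) give $\delta(t)\le C\varepsilon-\eta(t-t_1)/\tau_1$ for $t_1\le t<b$. Hence
$$J/J_0-1\le C\varepsilon-\frac{\eta(t-t_1)}{2\tau_1}\qquad\text{on }[t_1,1].$$
The integral of $\tau(J-J_0)$ over $[t_1,1]$ is then at most $(C\varepsilon-\eta/C)\tau_1^2<0$. The integral over $[0,t_1]$ is nonpositive by (5.0.7). This proves (5.0.1). ∎
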